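\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\FC}{FC}

\title{Mixed identities and the uniform Rokhlin property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Does every free minimal action of a countable amenable group have the uniform Rokhlin property? Without dimension assumptions on the action, a positive answer was known for abelian groups. We prove it for every amenable group that is not mixed-identity-free modulo a finite normal subgroup. For free minimal actions of these groups, Meyerovitch's dimension equals mean dimension, and zero mean dimension is equivalent to the small boundary property.
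\end{abstract}

\maketitle

\section{Introduction}

Let a countably infinite amenable group $\Gamma$ act on a compact metric space $X$. A \emph{castle} consists of finitely many open sets $V_i\subseteq X$ and finite shapes $S_i\subseteq\Gamma$ such that the sets $sV_i$, $s\in S_i$, are pairwise disjoint. The system has the \emph{uniform Rokhlin property} (URP) if it has castles with arbitrarily invariant shapes whose remainder is arbitrarily small, simultaneously for all invariant probability measures \cite{Ni1}.

Much of mean dimension theory rests on this property. Meyerovitch \cite{Me} introduced a dimension $\dim(X,\Gamma)\ge\mdim(X,\Gamma)$ that detects the obstruction to shift embeddability found by Dranishnikov and Levin \cite{DL}. Shi \cite{Sh} then proved a sharp embedding theorem for $\mathbb Z$-actions in terms of it. Under URP the two dimensions agree \cite[Theorem 9.2]{Me}, and the additional obstruction disappears.

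Does every free minimal system have URP? For $\mathbb Z$ this goes back to Lindenstrauss \cite{Lin}. Niu \cite{Ni2} proved it for $\mathbb Z^k$, and Naryshkin \cite[Corollary E]{Na} for abelian groups. For other amenable groups it holds under the small boundary property \cite{KS}. Glasner and Liu \cite{GlL} recently obtained URP together with comparison for all free actions on finite dimensional spaces; the same question for general free minimal systems is recorded as open in \cite{GuL}.

A \emph{mixed identity} of a group $G$ is a nontrivial element $w$ of $G*\langle\xi\rangle$ with $w(g)=e$ for all $g\in G$. A group with none is \emph{mixed-identity-free} (MIF). A system has the \emph{marker property} if for every finite $D\subseteq\Gamma$ there is an open $U$ with $\Gamma U=X$ whose translates $dU$, $d\in D$, are pairwise disjoint. Free minimal systems and their extensions have this property.

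\begin{theorem}\label{main}
Let $\Gamma$ be a countably infinite amenable group such that $\Gamma/N$ has a mixed identity for every finite normal subgroup $N$. Then every free $\Gamma$-system with the marker property has URP.
\end{theorem}

If $\Gamma$ has no nontrivial finite normal subgroup, a single mixed identity suffices. Nontrivial subnormal subgroups of MIF groups are MIF \cite[Proposition 5.4(c)]{HO}. So the theorem applies whenever some infinite subnormal subgroup of the amenable group $\Gamma$
\begin{enumerate}
\item satisfies a law, as solvable groups and groups of bounded exponent do; or
\item has two commuting infinite normal subgroups. This covers products of two infinite groups, nontrivial wreath products and weakly branch groups.
\end{enumerate}

\begin{corollary}\label{cor}
For every system as in Theorem \ref{main}:
\begin{enumerate}
\item $\dim(X,\Gamma)=\mdim(X,\Gamma)$.
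\item The mean dimension is zero if and only if the system has the small boundary property.
\item Any other such system that is topologically orbit equivalent to it has the same mean dimension, even if the groups differ.
\item If $\mdim(X,\Gamma)<d/2$, a generic $f\in C(X,[0,1]^d)$ induces an almost embedding into $([0,1]^d)^\Gamma$ in the sense of \cite{Me}. If the system also has comparison, a generic $f$ induces an embedding.
\end{enumerate}
\end{corollary}

We do not settle the question for all amenable groups. Amenable MIF groups exist \cite{Ja}, and the theorem says nothing about them. Nor do we prove comparison.

Markers give factors of small dimension, but for a non-abelian group these factors may be far from free. We remove their fixed points on sparse, well distributed sets, which keeps the dimension small. If URP fails, the fixed points that resist this process define an invariant random subgroup. We use its elements to build, one letter at a time, a substitution violating any proposed mixed identity.

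Section \ref{s2} introduces the factors, and Section \ref{s3} constructs the sparse sets. Section \ref{s4} reduces URP to the removal of fixed points. Section \ref{s5} concerns intersections of invariant random subgroups. Section \ref{s6} contains the two removal procedures, which are combined in Section \ref{s7}.

\section{Observables of small cost}\label{s2}

The letter $\mu$ always denotes an invariant Borel probability measure. For a Borel set $A$ and a finite cover $\mathcal C$ put
\[
\capa(A)=\sup_\mu\mu(A),\qquad
\ord(\mathcal C)=\sup_\mu\int\Big(\sum_{C\in\mathcal C}\mathbf 1_C-1\Big)\,d\mu .
\]
Then $\dim(X,\Gamma)=\sup_{\mathcal U}\inf_{\mathcal V}\ord(\mathcal V)$, where $\mathcal U$ runs over finite open covers and $\mathcal V$ over their finite open refinements. Norms on cubes are maximum norms, and F\o lner sets are two-sided. We use three standard facts.

\begin{itemize}
\item[(F1)] If bounded upper semicontinuous functions $\varphi_n$ decrease to $\varphi$, then $\sup_\mu\int\varphi_n\,d\mu$ decreases to $\sup_\mu\int\varphi\,d\mu$. Thus strict upper bounds for capacities of closed sets, or orders of closed covers, survive a small thickening.
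\item[(F2)] If $A$ is closed and $\capa(A)<t$, there is a finite $\Phi\subseteq\Gamma$ such that $|\{\gamma\in\Phi:\gamma x\in A\}|<t|\Phi|$ for every $x$ \cite[Proposition 9.1]{Me}.
\item[(F3)] Suppose that $b_1y,\dots,b_my$ are distinct points of a $\Gamma$-set and $|\Phi b_i\triangle\Phi|\le|\Phi|/m$ for all $i$. For $\gamma$ uniform in $\Phi$, the law of $\gamma y$ has atoms at most $2/m$. Indeed, for each $z$ the events $\{\gamma b_iy=z\}$ are disjoint.
\end{itemize}

\begin{lemma}\label{shrink}
Let $\dim(Y,\Gamma)<\delta$ and let $(U_i)$ be a finite open cover of $Y$. There is a closed cover $(C_i)$ of order less than $\delta$ with $C_i\subseteq U_i$. There are also pairwise disjoint open sets $O_i\subseteq U_i$ and closed sets $P_i\subseteq O_i$ with $\capa(Y\setminus\bigcup P_i)<\delta$.
\end{lemma}

\begin{proof}
Take an open refinement of order less than $\delta$, assign each member to some $U_i$ containing it, take unions and shrink. This gives $(C_i)$. Put $O_i=Y\setminus\bigcup_{j\ne i}C_j$. Obtain $P_i$ from $C_i$ by deleting a small open neighborhood of the set of points covered twice.
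\end{proof}

From now on $X$ is a free system with the marker property. An \emph{observable} is a continuous map $F=(f_1,\dots,f_n):X\to[0,1]^n$. Its \emph{cost} is
\[
c(F)=\sup_\mu\sum_i\mu(\{0<f_i<1\}).
\]
An \emph{extension} of $F$ is obtained by appending coordinates, and cost is subadditive under this operation. Write $x\equiv_Fx'$ if $F(\gamma x)=F(\gamma x')$ for all $\gamma$, and let $X_F=X/{\equiv_F}$. We regard sets and functions on $X_F$ as defined on $X$.

\begin{lemma}\label{cost}
$\dim(X_F,\Gamma)\le c(F)$.
\end{lemma}

\begin{proof}
Let $E\subseteq\Gamma$ be finite. By the brickwall lemma \cite[Lemma 2.2]{Me}, $\mathbb R^{n\times E}$ has arbitrarily fine locally finite closed covers with the following property. For some pairwise disjoint countable sets $A_{i,\gamma}\subseteq\mathbb R$, each $v$ lies in at most $1+\sum\mathbf 1_{A_{i,\gamma}}(v_{i,\gamma})$ members. After a diagonal translation, these sets miss $\{0,1\}$. The pullback under $x\mapsto(F(\gamma x))_{\gamma\in E}$ has order at most
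\[
\sup_\mu\sum_{i,\gamma}\mu(f_i\in A_{i,\gamma})\le c(F).
\]
Invariant measures on $X_F$ lift to $X$ by amenability. So $X_F$ has arbitrarily fine closed covers of order at most $c(F)$, and (F1) applies.
\end{proof}

\begin{lemma}\label{resolve}
For every finite $K\subseteq\Gamma\setminus\{e\}$ there is $C_K$ with the following property. If $B\subseteq X$ is closed and $\capa(B)<\beta$, some observable $R$ with $c(R)\le C_K\beta$ satisfies $\|R(kx)-R(x)\|=1$ for all $x\in B$ and $k\in K$.
\end{lemma}

\begin{proof}
Freeness, compactness and Urysohn's lemma give an observable that satisfies this equation on all of $X$. Multiply it by a cutoff equal to $1$ on $B\cup KB$ and supported in a small neighborhood of that set.
\end{proof}

Given a finite $D\subseteq\Gamma$, take $U$ as in the marker property. Choose an observable $\phi:X\to[0,1]$ that vanishes off $U$ and such that the translates of $\{\phi>3/4\}$ cover $X$. We call $\phi$ a \emph{$D$-marker}. It has cost at most $1/|D|$, and
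\begin{equation}\label{marker}
\phi(z)>3/4\ \Longrightarrow\ \phi(d^{-1}d'z)=0\quad\text{for distinct }d,d'\in D.
\end{equation}
For such $z$ the points $dz$, $d\in D$, are distinct in $X_\phi$. So every orbit in $X_\phi$ has at least $|D|$ points.

An \emph{$F$-entourage} is the preimage $\Delta\subseteq X^2$ of a symmetric open neighborhood of the diagonal of $X_F^2$. Put
\[
L_F(k)=\{x:kx\equiv_Fx\},\qquad L_\Delta(k)=\{x:(x,kx)\in\Delta\}.
\]
Compactness gives one more fact.
\begin{itemize}
\item[(F4)] An open set that contains a finite intersection $\bigcap\gamma_i^{-1}L_F(k_i)$ also contains $\bigcap\gamma_i^{-1}L_\Delta(k_i)$ for all small enough $\Delta$.
\end{itemize}

\section{Colorings and sparse sampling}\label{s3}

A \emph{weighted graph} on a system $Y$ is a family of continuous functions $a_h:Y\to[0,1]$, $h\in\Gamma$, all but finitely many zero, with $a_h(y)=a_{h^{-1}}(hy)$ and $\sum_ha_h\le1$. For $R\subseteq Y^2$ let
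\[
\langle R\rangle_\mu=\sum_h\int a_h(y)\mathbf 1_R(y,hy)\,d\mu(y).
\]
The \emph{loop weight} is $\sup_\mu\langle\text{diagonal}\rangle_\mu$. The \emph{defect} of a family $\mathcal C$ of sets is $\sup_\mu\langle\bigcup_{C\in\mathcal C}C^2\rangle_\mu$.

It is essential that the constants below do not depend on the graph. The first proof adapts Linial's polynomial color reduction \cite{Li}, in the defective form due to Kuhn \cite{Ku}.

\begin{lemma}\label{color}
For every $\epsilon>0$ there is $N$ such that the following holds. If $\dim(Y,\Gamma)<1$, then for every weighted graph of loop weight at most $\alpha$ there is an open cover of $Y$ by $N$ sets with defect less than $\alpha+\epsilon$.
\end{lemma}

\begin{proof}
Let $q=2^j$ with $j\ge2$. We claim that a closed cover $\mathcal C$ by at most $q^3$ sets can be replaced by one by $q^2$ sets, increasing the defect by at most $12q^{-1/2}$.

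By (F1) and Lemma \ref{shrink}, after an arbitrarily small increase of the defect we may assume that $\ord(\mathcal C)<1$ and that the interiors of the members cover $Y$. The points lying in more than $2\sqrt q$ members form a closed set. It has an open neighborhood $Z$ with $\capa(Z)<q^{-1/2}$.

Assign to the members $C$ the graphs $\Lambda_C\subseteq\mathbb F_q^2$ of distinct polynomials of degree at most two. Each graph has $q$ points, and two of them share at most two points. For $c\in\Lambda_C$ define the upper semicontinuous function
\[
\beta_{C,c}(y)=\sum_ha_h(y)\,\mathbf 1\big[hy\in C'\setminus Z\text{ for some }C'\ne C\text{ with }c\in\Lambda_{C'}\big].
\]
Then $\sum_{c\in\Lambda_C}\beta_{C,c}\le4\sqrt q$. Hence the open sets
\[
U_c=\bigcup_{C:\,c\in\Lambda_C}\{y\in\operatorname{int}C:\beta_{C,c}(y)<5q^{-1/2}\}
\]
cover $Y$. Shrink them to a closed cover $(D_c)$ of order less than $1$.

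For $y\in D_c$ fix a member $C$ witnessing $y\in U_c$. If also $hy\in D_c$, then $hy\in C$, or $hy\in Z$, or $h$ is counted in $\beta_{C,c}(y)$. The first case contributes at most the old defect. The second contributes at most $q^{-1/2}$, by symmetry of the graph. The third contributes at most $5q^{-1/2}\int\sum_c\mathbf 1_{D_c}\,d\mu\le10q^{-1/2}$. This proves the claim.

By (F1), a fine enough closed cover has defect less than $\alpha+\epsilon/2$. Since $4^{j+1}\le8^j$, repeated use of the claim reduces its size to $N=4^{j_0}$ and adds at most $12\sum_{j\ge j_0}2^{-j/2}$ to the defect. Choose $j_0\ge2$ to make this less than $\epsilon/2$, and thicken.
\end{proof}

\begin{lemma}\label{balance}
For all $M\in\mathbb N$ and $\epsilon>0$ there is $\delta>0$ such that the following holds. If $\dim(Y,\Gamma)<\delta$ and a weighted graph has loop weight at most $\delta$, there are disjoint closed sets $B_1,\dots,B_M$ with $\capa(Y\setminus\bigcup B_b)<\epsilon$ and
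\[
\Big\langle\bigcup_bB_b^2\Big\rangle_\mu\le\frac1M\langle Y^2\rangle_\mu+\epsilon\quad\text{for all }\mu.
\]
\end{lemma}

\begin{proof}
Lemmas \ref{color} and \ref{shrink} give $N=N(\epsilon)$, disjoint open sets $O_1,\dots,O_N$ of defect less than $\delta+\epsilon/4$, and closed sets $P_n\subseteq O_n$ that cover all but capacity $\delta$.

We color $P_1,\dots,P_N$ in turn. At stage $n$, let $\omega_b(y)$ be the sum of $a_h(y)$ over those $h$ for which $hy$ is in the closed set already given color $b$. Let $\sigma_n(y)$ be the corresponding sum for $O_1\cup\dots\cup O_{n-1}$. Then $\omega_b$ is upper semicontinuous, $\sigma_n$ is lower semicontinuous, and $\sum_b\omega_b\le\sigma_n$. So the sets $\{\omega_b<\sigma_n/M+\epsilon/4\}$ form an open cover. Take disjoint closed subsets $Q_b$ of them that cover all but capacity $\delta$, and give color $b$ to $P_n\cap Q_b$.

The uncolored set has capacity at most $(N+1)\delta$. By symmetry, monochromatic edges between different sets $P_n$ have weight at most
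\[
2\sum_n\int_{P_n}(\sigma_n/M+\epsilon/4)\,d\mu\le\langle Y^2\rangle_\mu/M+\epsilon/2 .
\]
The remaining monochromatic edges have weight at most $\delta+\epsilon/4$. Take $\delta$ small.
\end{proof}

A \emph{kernel} on $Y$ is a finite family of measures $\kappa_{i,y}=\sum_h\kappa_{i,h}(y)\delta_{hy}$ depending on $y\in Y$. The sums are finite, the coefficients are continuous and nonnegative, and the \emph{load} $\Lambda(z)=\sum_{i,h}\kappa_{i,h}(h^{-1}z)$ is required to be at most $1$. Note that $\int\sum_i\kappa_{i,y}(f)\,d\mu=\int f\Lambda\,d\mu$.

The kernel is \emph{$\delta$-diffuse} if there are continuous $\rho_i\ge0$ with $\sum\rho_i\le1$ such that $\kappa_{i,y}$ has mass at most $\rho_i(y)$ and atoms at most $\delta\rho_i(y)$. The union of $n$ such kernels, each scaled by $1/n$, is again $\delta$-diffuse. So the next lemma applies to any fixed number of kernels at once.

\begin{lemma}[Sparse sampling]\label{sample}
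For every $\epsilon>0$ there is $\delta>0$ such that the following holds. If $\dim(Y,\Gamma)<\delta$ and $\kappa$ is a $\delta$-diffuse kernel, there is a continuous $\psi\ge0$ with $\capa(\operatorname{supp}\psi)<\epsilon$ and
\[
\sup_\mu\int\sum_i|\kappa_{i,y}(\psi)-\kappa_{i,y}(1)|\,d\mu(y)<\epsilon .
\]
\end{lemma}

\begin{proof}
Assume $\epsilon<1$. Fix $M>8/\epsilon^2$, and then a small $\epsilon'>0$. Any $\delta$-diffuse kernel defines a weighted graph
\[
a_g(z)=\sum_{i,h}\frac{\kappa_{i,h}\,\kappa_{i,gh}}{\rho_i}(h^{-1}z),
\qquad\text{with}\qquad
\langle R\rangle_\mu=\int\sum_i\frac{\kappa_{i,y}^{\otimes2}(R)}{\rho_i(y)}\,d\mu ,
\]
where $0/0=0$. Its loop weight is at most $\delta$. Apply Lemma \ref{balance} with $M$ and $\epsilon'$. A measure $\kappa$ of mass $m$ satisfies
\[
\sum_b\Big(\kappa(B_b)-\frac mM\Big)^2=\sum_b\kappa(B_b)^2-\frac{m^2}M+\frac{2m}M\,\kappa\Big(Y\setminus\bigcup B_b\Big).
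\]
Apply this to $\kappa_{i,y}$, divide by $\rho_i(y)$, sum and integrate. The result is at most $3\epsilon'$. By Cauchy--Schwarz,
\begin{equation}\label{equi}
\int\sum_i|M\kappa_{i,y}(B_1)-\kappa_{i,y}(1)|\,d\mu\le M\sqrt{3\epsilon'} .
\end{equation}

Now let $\Lambda$ be the load of the given kernel. Let $\chi:Y\to[0,1]$ be continuous, zero on $\{\Lambda\le\epsilon/4\}$ and one on $\{\Lambda\ge\epsilon/2\}$. Apply the preceding paragraph to the union of $\kappa/2$ and $\chi\kappa/2$. For small $\epsilon'$, the left side of \eqref{equi} is at most $\epsilon/8$ for both $\kappa$ and $\chi\kappa$.

The estimate for $\kappa$ gives $M\int_{B_1}\Lambda\,d\mu\le2$. So $B=B_1\cap\{\Lambda\ge\epsilon/4\}$ has capacity less than $\epsilon$. Let $\psi=M\chi\zeta$, where $\zeta$ is a cutoff equal to $1$ on $B$ and supported in a small neighborhood of $B$ that misses $B_2,\dots,B_M$. Then $\psi=M\chi\mathbf 1_{B_1}$ on $\bigcup B_b$. The estimate for $\chi\kappa$ bounds the error by
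\[
\epsilon/8+M\epsilon'+\int(1-\chi)\Lambda\,d\mu\le 5\epsilon/8+M\epsilon'<\epsilon .\qedhere
\]
\end{proof}

\section{A criterion for the uniform Rokhlin property}\label{s4}

\begin{proposition}\label{criterion}
Suppose that for every $g\ne e$ and $\delta>0$ some observable $F$ has $c(F)<\delta$ and $\capa(L_F(g))<\delta$. Then $X$ has URP.
\end{proposition}

\begin{proof}
Fix $g\ne e$. We first construct a locally constant function $c_g$ with values in $\{0,1,2\}$, defined off a closed set of arbitrarily small capacity, with $c_g(gx)\ne c_g(x)$ whenever both are defined.

Given $\epsilon$, take $N$ from Lemma \ref{color}, and then take $\delta$ much smaller than $\epsilon/N$. On $X_F$ use the graph $a_g=a_{g^{-1}}=1/2$. Lemmas \ref{color} and \ref{shrink} give a locally constant function $\varphi$ with values in $\{1,\dots,N\}$ and defect less than $\delta+\epsilon$, defined off a closed set of capacity less than $\delta$.

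Call $x$ proper if $\varphi$ is defined at $x$ and $g^{\pm1}x$, and $\varphi(x)\ne\varphi(g^{\pm1}x)$. In increasing order of $\varphi$, give each proper point the least color in $\{0,1,2\}$ not yet given to $g^{\pm1}x$. This color depends only on $\varphi(g^ix)$ for $|i|\le N+1$. Restrict to the open set of proper points where all these values are defined. This gives $c_g$, off capacity at most $4(\delta+\epsilon)+(2N+3)\delta$.

Next consider the free zero-dimensional system
\[
\Omega=\{\omega\in\{0,1,2\}^{(\Gamma\setminus\{e\})\times\Gamma}:\omega(g,g\gamma)\ne\omega(g,\gamma)\text{ for all }g,\gamma\},
\]
with $(h\omega)(g,\gamma)=\omega(g,\gamma h)$. Free systems with the small boundary property have URP \cite[Theorem 3.13]{KS}. So $\Omega$ has a castle $(S_i,V_i)$ with shapes as invariant as we wish and remainder of capacity less than $\epsilon$. By (F1) we may take the $V_i$ clopen. They then depend on a finite set $K\times E$ of coordinates.

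Choose $c_g$ for $g\in K$. Let $O$ be the open set of $x$ for which $c_g(\gamma x)$ is defined for all $(g,\gamma)\in K\times E$. A partial proper $3$-coloring of a graph of degree at most two extends to a total one. So for every $x\in X$ some $\omega_x\in\Omega$ agrees with all the defined values $c_g(\gamma x)$.

The sets $V_i'=\{x\in O:\omega_x\in V_i\}$ are open. If $\gamma x\in O$, then $\gamma x\in V_i'$ exactly when $\gamma\omega_x\in V_i$. Hence $(S_i,V_i')$ is a castle. Apply (F2) to the remainder in $\Omega$ and integrate over $x$. This bounds the capacity of the remainder in $X$ by $\epsilon+|\bigcup S_i|\capa(X\setminus O)$, and the last term can be made arbitrarily small.
\end{proof}

\begin{corollary}\label{tight}
Suppose that $X$ does not have URP, and let $0<\eta<1$. There are $\epsilon_1>0$ and a finite $K_0\subseteq\Gamma\setminus\{e\}$ such that every $F$ with $c(F)<\epsilon_1$ satisfies $\mu(\bigcup_{k\in K_0}L_F(k))>1-\eta$ for some $\mu$.
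\end{corollary}

\begin{proof}
By Proposition \ref{criterion}, for some $g\ne e$ the quantity $\lambda(\epsilon)=\inf_{c(F)<\epsilon}\capa(L_F(g))$ increases to a positive limit as $\epsilon\downarrow0$. Choose $t$ slightly above the limit and $\epsilon_1$ with $\lambda(2\epsilon_1)>(1-\eta)t$. Choose $G$ with $c(G)<\epsilon_1$ and $\capa(L_G(g))<t$, and take $\Phi$ from (F2) for this set.

Given $F$, some $\mu$ gives $L=L_F(g)\cap L_G(g)$ measure more than $(1-\eta)t$. The proportion of $\gamma\in\Phi$ with $\gamma x\in L$ is always below $t$ and has mean $\mu(L)$. So it is positive with probability more than $1-\eta$. Take $K_0=\{\gamma^{-1}g\gamma:\gamma\in\Phi\}$.
\end{proof}

\section{Intersections of invariant random subgroups}\label{s5}

Let $C(a)$ be the centralizer of $a$, and let $\FC$ be the normal subgroup of elements of $\Gamma$ with finite conjugacy class. We consider two conditions on a random subgroup $S$:
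\begin{itemize}
\item[(I)] almost surely, $S\cap\FC=\{e\}$;
\item[(II)] almost surely, $S\cap C(a)$ has finite index in $C(a)$ for every $a\in S\setminus\{e\}$.
\end{itemize}
Combining recurrence with commutators is a familiar device for invariant random subgroups; compare \cite{Gl}.

\begin{lemma}\label{irs}
Let $(S,S')$ be random subgroups whose joint law is conjugation invariant, and let $S$ satisfy \textup{(I)} and \textup{(II)}. Suppose that $S'$ satisfies \textup{(I)} or is a fixed infinite normal subgroup. Then almost surely, if $S$ and $S'$ are nontrivial, so is $S\cap S'$.
\end{lemma}

\begin{proof}
Otherwise, pass to an ergodic component on which both are nontrivial and $S\cap S'=\{e\}$. Then $S$ is infinite. Indeed, there are only countably many finite subgroups, and one of positive probability has finitely many conjugates and so lies in $\FC$.

We claim that almost surely $S'\cap aS'a^{-1}$ is infinite for some $a\in S\setminus\{e\}$. This is clear if $S'$ is an infinite normal subgroup. Otherwise choose $g\notin\FC$ with $p=\Pr(g\in S')>0$. By the mean ergodic theorem, along some F\o lner sequence the set $\{\gamma:\gamma^{-1}g\gamma\in S'\}$ almost surely has density $p$. By invariance, the same holds for every conjugate of $S'$.

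Take more than $1/p$ distinct elements $a_i\in S$. For some $i\ne j$, the sets belonging to $a_iS'a_i^{-1}$ and $a_jS'a_j^{-1}$ meet in positive upper density. Cosets of $C(g)$ have density zero, so these two subgroups share infinitely many conjugates of $g$. The claim follows with $a=a_i^{-1}a_j$.

The conditional law of $S$ given $S'$ is invariant under conjugation by $S'$. So we can fix $a\ne e$ and a typical $S'$ for which $T=S'\cap aS'a^{-1}$ is infinite and $a\in S$ has positive conditional probability. By Poincar\'e recurrence, for almost every $S$ containing $a$ there are infinitely many $b\in T$ with $b^{-1}ab\in S$. For these $b$,
\[
a^{-1}(b^{-1}ab)=(a^{-1}b^{-1}a)b\in S\cap S'=\{e\}.
\]
Thus $S'\cap C(a)$ is infinite. By (II) it meets $S$ nontrivially, a contradiction.
\end{proof}

\section{Removing fixed points}\label{s6}

The first procedure will give conditions (I) and (II).

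\begin{lemma}\label{thin}
For $a\ne e$ and $\epsilon>0$ there are $\delta>0$ and $m$ with the following property. Let $c(F)<\delta$ and let $Z\subseteq X$ be closed. Suppose that $a\in\FC$, or that every point of $Z$ has a $C(a)$-orbit of size at least $m$ in $X_F$. Then $F$ has an extension $F'$ with $c(F')<\epsilon$ and $\capa(Z\cap L_{F'}(a))<\epsilon$.
\end{lemma}

\begin{proof}
If $a\in\FC$, appending a $D$-marker for a large $D$ makes every $C(a)$-orbit large at arbitrarily small cost. So consider the second case.

By compactness and (F3), there is a F\o lner set $\Phi\subseteq C(a)$ such that $|\Phi|^{-1}\sum_{b\in\Phi}\delta_{by}$ has atoms at most $2/m$ for all $y$ in a neighborhood of the image of $Z$ in $X_F$. Multiply by a cutoff $\rho(y)$ supported in that neighborhood and equal to $1$ on $Z$. This gives a $(2/m)$-diffuse kernel $\kappa$.

Take $\psi$ from Lemma \ref{sample}, with error parameter much smaller than $\epsilon$. Extend $F$ by Lemma \ref{resolve} with $B=\operatorname{supp}\psi$ and $K=\{a\}$. The set $L_{F'}(a)$ is $C(a)$-invariant and misses $B$. So $\kappa_y(\psi)=0$ and $\kappa_y(1)=1$ on $Z\cap L_{F'}(a)$, which gives the bound.
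\end{proof}

For the second procedure, fix a word
\begin{equation}\label{word}
w(\xi)=h_\ell\xi^{e_\ell}\cdots h_1\xi^{e_1},\qquad \ell\ge1,\ h_j\in\Gamma,\ e_j=\pm1 .
\end{equation}
Call $j<\ell$ \emph{critical} if $e_{j+1}=-e_j$. Assume that $h_j\notin\FC$ for every critical $j$, and that the set $W=\{w(g):g\in\Gamma\}$ is finite. Let $H$ be the set of products of at most $2\ell$ of the elements $h_j^{\pm1}$, and put $r=|H|+2\ell$.

An \emph{$(E,\epsilon)$-joining} of $\mu$ is a probability measure on $X^r$ whose marginals are within $\epsilon$ of $\mu$ and which each element of $E$, acting diagonally, moves by at most $\epsilon$. Distances are in total variation.

\begin{proposition}\label{walk}
Let $K\subseteq\Gamma\setminus\{e\}$ be finite and nonempty, and put $\theta=1/(100\ell^2|K|)$. For every finite $E\subseteq\Gamma$ and $\epsilon>0$ there is $\delta>0$ with the following property. If $c(F)<\delta$ and $\Delta$ is an $F$-entourage, there are an extension $F'$ with $c(F')<\epsilon$ and an $F'$-entourage $\Delta'\subseteq\Delta$ such that every $\mu$ satisfies at least one of:
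\begin{itemize}
\item[(a)] $\mu(L_\Delta(k)\setminus L_{\Delta'}(k))\ge\theta$ for some $k\in K$;
\item[(b)] some $(E,\epsilon)$-joining of $\mu$ gives $\bigcup_{k\in K}L_{\Delta'}(k)^r$ measure at most $1-1/(20\ell)$.
\end{itemize}
\end{proposition}

Both alternatives persist when $\Delta'$ is made smaller. If both fail, we run a randomized version of Ab\'ert's argument against group laws \cite{Ab}.

\begin{proof}
\emph{Histories.} We use finite sets $U_0,\Phi_0,\dots,\Phi_\ell\subseteq\Gamma$ and integers $m_0,\dots,m_\ell$, chosen below. A history of length $0$ is a pair $(u_0,u)\in U_0\times\Phi_0$. Put $q_0=uu_0$ and $\xi_0=e$.

At step $j$ we append one of two things. Either we append a \emph{move} $(t,\gamma,k)$, with $1\le t\le m_j$, $\gamma\in\Phi_j$ and $k\in K$, and put $v_j=\gamma^{-1}k\gamma$. Or we append a failure symbol and put $v_j=e$. A history without failure symbols is \emph{alive}. Define group elements by
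\[
\xi_j^{e_j}=\xi_{j-1}^{e_j}v_j,\qquad p_j=\xi_j^{e_j}q_{j-1},\qquad q_j=h_jp_j .
\]
For $1\le i<j$, let $s_{ij}=q_{i-1}$ if $e_i=e_j$, and $s_{ij}=p_i$ otherwise. Let $d_j=b^{-1}h_jb$, where $b=h_{j-1}\cdots h_1u$. For a point $y$ of any $\Gamma$-set:
\begin{itemize}
\item[(A)] If $v_j$ fixes $s_{ij}y$ for all $i<j\le\ell$, then $q_\ell y=w(\xi_\ell)q_0y$.
\item[(B)] If $v_1,\dots,v_j$ fix $Hq_0y$ pointwise, then $u_0p_j^{-1}q_jy=d_ju_0y$.
\end{itemize}
For (A), induction on $j$ shows that $\xi_j^{e_i}q_{i-1}y=p_iy$ for all $i\le j$. For (B), expand $p_j^{-1}h_jp_jy$. Each $v_i^{\pm1}$ is applied to a point of $Hq_0y$ and can be deleted.

\smallskip
\emph{Parameters.} Step $j$ consists of $m_j$ rounds. In each round we apply Lemma \ref{sample} to at most $\ell$ kernels, with error at most $\theta$ for each. We then extend the observable by Lemma \ref{resolve}, for $K$ and $\operatorname{supp}\psi$. Any prescribed bound on the cost after a round can be met if the cost before it is small enough and the kernels are diffuse enough.

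Put $m_\ell=2|W|$ and work backwards from the final cost $\epsilon$. Given $m_j$, we obtain $\alpha_j>0$ such that step $j$ can be carried out if its initial cost is below $\alpha_j$ and its kernels are $\alpha_j$-diffuse. If $j\ge2$, we then take $m_{j-1}\ge1/\alpha_j$. Finally take $m_0\ge4/\min_j\alpha_j$ and $\delta=\alpha_1/2$.

By (F3) for the conjugation action, choose $\Phi_0$ so that, for $u$ uniform in $\Phi_0$ and $j$ critical, the law of $d_j$ has atoms at most $2/m_0$. Let $D$ be a finite set of size at least $m_0$ containing all values of all the $d_j$. Let $\phi$ be a $D$-marker and put $F_0=(F,\phi)$, so that $c(F_0)<\alpha_1$.

Using a partition of unity on $X_{F_0}$, choose $u_0$ at random from a finite set $U_0$ so that $\phi(u_0y)>3/4$. Choose $u\in\Phi_0$ uniformly and independently. This defines probabilities $P_y(\omega)$ on histories of length $0$, continuous in $y\in X_{F_0}$.

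For a history of length $j-1$, let $\Sigma$ list the elements of $Hq_0$ and the $q_i,p_i$ with $i<j$, padded by repetition to length $r$. Choose the F\o lner sets $\Phi_1,\dots,\Phi_\ell$ successively so that:
\begin{itemize}
\item the uniform measure on $\Phi_j$ moves by at most $\epsilon$ under left translation by $E$, and under right translation by any possible entry of $\Sigma$;
\item the set $\Phi_j'$ of $\gamma\in\Phi_j$ with $\gamma s\in\Phi_j$ for every possible entry $s$ has size at least $(1-\theta)|\Phi_j|$;
\item for every $z\in X_{F_0}$ and $\gamma$ uniform in $\Phi_j$, the law of $\gamma z$ has atoms at most $2/m_0$.
\end{itemize}
The last condition is possible by (F3), since $|DU_0z|\ge m_0$.

There are finitely many histories. By (B) and (F4) we can choose an $F_0$-entourage $\Delta_0\subseteq\Delta$ with the following property. If every move $(t,\gamma,k)$ of an alive history of length $j$ satisfies $\gamma Hq_0y\subseteq L_{\Delta_0}(k)$, then
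\begin{equation}\label{near}
|\phi(d^{-1}u_0p_j^{-1}q_jy)-\phi(d^{-1}d_ju_0y)|<1/4\quad\text{for all }d\in D .
\end{equation}

\smallskip
\emph{Round $t$ of step $j$.} Let $G$ be the current observable. Choose a continuous $g:X_G^2\to[0,1]$ equal to $1$ near the diagonal, such that $g(x,x')>0$ implies
\begin{equation}\label{gate}
(x,x')\in\Delta_0\quad\text{and}\quad\|G(\beta x)-G(\beta x')\|<1/2\ \text{ for all }\beta\in\Phi_j\Phi_j^{-1}.
\end{equation}
For an alive history $\omega$ of length $j-1$, $\gamma\in\Phi_j'$ and $k\in K$, put
\[
\pi_y(\omega,\gamma,k)=\frac1{|\Phi_j||K|}\prod_{s\in\Sigma}g(\gamma sy,k\gamma sy).
\]
Consider the point masses $P_y(\omega)\pi_y(\omega,\gamma,k)\,\delta_{\gamma q_{j-1}y}$ on $X_G$. Their total load is at most $1$, because the terms with a given value of $\gamma q_{j-1}\in\Phi_j$ contribute at most $1/|\Phi_j|$. We group them into a kernel in $j$ ways:
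\begin{itemize}
\item Kernel $0$ is indexed by $\omega$, with $\rho_\omega(y)=P_y(\omega)$.
\item Kernel $i$, for $1\le i<j$, is indexed by $(\gamma s_{ij},k)\in\Phi_j\times K$, with $\rho=1/(|\Phi_j||K|)$.
\end{itemize}
We check below that these are $\alpha_j$-diffuse. Take $\psi$ from Lemma \ref{sample}, and append the observable $R_t$ given by Lemma \ref{resolve} for $\operatorname{supp}\psi$. Put
\[
J^0_y(\omega)=\sum_{\gamma,k}\pi_y(\omega,\gamma,k),\qquad
J_y(\omega)=\sum_{\gamma,k}\pi_y(\omega,\gamma,k)\psi(\gamma q_{j-1}y).
\]
Given $\omega$, the move $(t,\gamma,k)$ is assigned probability
\begin{equation}\label{trans}
\frac1{m_j}\cdot\frac{\pi_y(\omega,\gamma,k)\,\psi(\gamma q_{j-1}y)}{\max\{J_y(\omega),\,1/(4|K|)\}} .
\end{equation}
Each value of $t$ receives total probability at most $1/m_j$. Whatever is left after all $m_j$ rounds goes to failure, and a failed history fails at all later steps. All probabilities are continuous on the current factor.

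\smallskip
\emph{Diffuseness.} Fix $y$ and $\omega$, and write $z=q_{j-1}y$. Let $(t,\gamma,k)$ and $(t',\gamma',k')$ be moves of positive probability with $t<t'$, giving $v_j$ and $v_j'$. Then $\|R_t(\gamma v_jz)-R_t(\gamma z)\|=1$. By \eqref{gate} in round $t'$, also $\|R_t(\gamma v_j'z)-R_t(\gamma z)\|<1/2$. Therefore
\begin{equation}\label{sep}
\|R_t(\gamma v_jz)-R_t(\gamma v_j'z)\|>1/2 .
\end{equation}
So, given $\omega$, the law of $q_jy$ on alive histories has atoms at most $1/m_j$ in every factor used after step $j$.

Kernel $0$ is always $(2/m_0)$-diffuse, by the choice of the F\o lner sets. This settles step $1$. For kernel $i\ge1$ at step $j+1$, we must bound the atoms of $s_{i,j+1}^{-1}q_jy$ on alive histories. Unless $i=j$ and $j$ is critical, $s_{i,j+1}$ is determined by the history of length $j-1$, and the atoms are at most $1/m_j$.

In the remaining case the point is $p_j^{-1}q_jy$. Fix $u_0$, and take two alive histories of positive probability with different values $d,d'$ of $d_j$. By \eqref{near} and \eqref{marker}, the function $\phi(d^{-1}u_0\,\cdot)$ exceeds $1/2$ at the first point and is below $1/4$ at the second. So the atoms are at most $2/m_0$. This completes the construction of $F'$.

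\smallskip
\emph{Choice of $\Delta'$.} Take an $F'$-entourage $\Delta'\subseteq\Delta$ on which all the functions $g$ equal $1$. Call an alive history of length $\ell$ \emph{good at $y$} if, for every $j$, its $j$th move $(t,\gamma,k)$ satisfies $\gamma s_{ij}y\in L_{\Delta'}(k)$ for all $i<j$. By (A) and (F4), for small enough $\Delta'$ a good history satisfies
\[
\max_{\gamma\in\Phi_\ell}\big\|F'(\gamma v_\ell q_{\ell-1}y)-F'(\gamma\,\xi_{\ell-1}^{-e_\ell}h_\ell^{-1}w_0q_0y)\big\|<1/4
\]
for some $w_0\in W$. Given $y$, $w_0$ and the history of length $\ell-1$, inequality \eqref{sep} allows this for at most one value of $t$. Hence, for every $y$,
\begin{equation}\label{half}
P_y(\text{good})\le|W|/m_\ell=1/2 .
\end{equation}

\smallskip
\emph{Conclusion.} Suppose that (a) and (b) both fail for $\mu$. Draw $y$ from $\mu$ and then a history from $P_y$. For an independent uniform $\gamma\in\Phi_j$, the law of $(\gamma sy)_{s\in\Sigma}$ is an $(E,\epsilon)$-joining of $\mu$. So, outside probability $1/(20\ell)+\theta$, we have $\gamma\in\Phi_j'$ and $\gamma\Sigma y\subseteq L_{\Delta'}(k)$ for some $k\in K$.

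Consider any round of step $j$. By Markov's inequality, alive histories with $J^0<1/(2|K|)$ have probability at most $1/(10\ell)+2\theta$. By the estimate for kernel $0$, those with $|J-J^0|>1/(4|K|)$ have probability at most $4|K|\theta$. For all other alive histories the round receives its full share $1/m_j$. So the probability of ever failing is at most
\[
1/10+6\ell|K|\theta\le0.16 .
\]

Fix $1\le i<j$. A $j$th move of positive probability has $\gamma s_{ij}y\in L_\Delta(k)$, by \eqref{gate}. Let $\kappa$ be kernel $i$. By \eqref{trans}, the probability of a $j$th move with $\gamma s_{ij}y\notin L_{\Delta'}(k)$ is at most the average over the rounds of
\[
4|K|\int\sum_{(\beta,k)\in\Phi_j\times K}\kappa_{(\beta,k),y}(\psi)\,\mathbf 1\big[\beta y\in L_\Delta(k)\setminus L_{\Delta'}(k)\big]\,d\mu(y).
\]
Replacing $\psi$ by $1$ changes the integral by at most $\theta$. After that replacement it is at most $\theta$, because (a) fails and each mass is at most $1/(|\Phi_j||K|)$. Summing over $i$ and $j$ gives at most $8\ell^2|K|\theta=0.08$.

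So the history is good with probability at least $0.76$, contradicting \eqref{half}.
\end{proof}

\section{Proof of the main theorem}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ does not have URP.

If $\FC$ is finite, $\Gamma/\FC$ has a mixed identity. Lift its reduced form to $\Gamma$ and drop the rightmost constant. This gives a word \eqref{word} with finitely many values and with critical constants outside $\FC$. In this case put $\eta=1/(40\ell r)$. If $\FC$ is infinite, put $\eta=1/2$. Take $\epsilon_1$ and $K_0$ from Corollary \ref{tight}.

Let $\Gamma_n$ be an increasing exhaustion of $\Gamma$ by finite symmetric sets containing $e$. A \emph{task} is an element $a\ne e$ or, when $\FC$ is finite, a finite nonempty set $K\subseteq\Gamma\setminus\{e\}$. List the tasks so that each occurs infinitely often. Given $\epsilon_n$, choose $\epsilon_{n+1}\le\epsilon_n/2$ below the number $\delta$ supplied for task $n$ and $\epsilon_n$. Here we use Lemma \ref{thin} for an element, and Proposition \ref{walk} with $E=\Gamma_n$ for a set.

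Fix $N$. Start with the zero observable $F_{N+1}$ and $\Delta_{N+1}=X^2$. For $n=N,\dots,1$ construct an extension $F_n$ of $F_{n+1}$ with $c(F_n)<\epsilon_n$, and an $F_n$-entourage $\Delta_n$, as follows.
\begin{itemize}
\item If task $n$ is a set, apply Proposition \ref{walk} to $(F_{n+1},\Delta_{n+1})$.
\item If it is an element $a$, apply Lemma \ref{thin}. Take $Z=X$ if $a\in\FC$. Otherwise let $Z$ be the closed set of $x$ for which there are $b_1,\dots,b_m\in C(a)\cap\Gamma_N$ with $x\notin L_{\Delta_{n+1}}(b_i^{-1}b_j)$ for all $i\ne j$. Here $m$ is given by the lemma and does not depend on $N$. By (F1), choose $\Delta_n$ with $\capa(Z\cap L_{\Delta_n}(a))<\epsilon_n$.
\end{itemize}
In both cases shrink $\Delta_n$ so that $\gamma\Delta_n\circ\gamma'\Delta_n\subseteq\Delta_{n+1}$ for all $\gamma,\gamma'\in\Gamma_n$. Let $\mu_N$ be the measure that Corollary \ref{tight} provides for $F_1$.

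Put $S_n(x)=\{k:x\in L_{\Delta_n}(k)\}$, with $S_n(x)=\Gamma$ for $n>N$. These sets increase with $n$. For $k,k'\in S_n(x)\cap\Gamma_n$ and $\gamma\in\Gamma_n$,
\begin{equation}\label{approx}
k^{-1},\,kk'\in S_{n+1}(x),\qquad\gamma S_n(x)\gamma^{-1}\subseteq S_{n+1}(\gamma x).
\end{equation}
Along a subsequence of $N$, the law of $(S_n(x))_n$ under $\mu_N$ converges to the law of a random sequence $(S_n)_n$. Let $S=\bigcup_nS_n$, and let $\nu$ be its law.

By \eqref{approx}, $S$ is a subgroup, and $\Pr(A\subseteq S)\le\Pr(\gamma A\gamma^{-1}\subseteq S)$ for every finite $A$ and every $\gamma$. Equality follows by symmetry, so $\nu$ is conjugation invariant. Moreover $S$ meets $K_0$ with probability at least $1-\eta$.

Suppose that task $n$ is $a$. If $a\in\FC$, then $\Pr(a\in S_n)\le\epsilon_n$. Otherwise consider the event that $a\in S_n$ and some $b_1,\dots,b_m\in C(a)$ have $b_i^{-1}b_j\notin S_{n+1}$ for all $i\ne j$. It is an increasing union of clopen events of probability at most $\epsilon_n$. It contains the event that $a\in S_n$ and $S\cap C(a)$ has infinite index in $C(a)$. Letting $n\to\infty$ shows that $S$ satisfies (I) and (II).

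If $\FC$ is infinite, Lemma \ref{irs} with $S'=\FC$ contradicts (I). So assume that $\FC$ is finite.

By Lemma \ref{irs} and induction, under every invariant coupling of $r$ copies of $\nu$ the intersection of the $r$ subgroups is nontrivial with probability at least $1-r\eta$. These couplings form a compact set. Hence there is one finite $K\subseteq\Gamma\setminus\{e\}$ such that
\begin{equation}\label{common}
\Pr\big(K\cap S^{(1)}\cap\dots\cap S^{(r)}\ne\emptyset\big)>1-1/(20\ell)
\end{equation}
under all of them.

Let $n\to\infty$ through the indices whose task is $K$, and let $N=N(n)$ grow fast enough along the subsequence. Then the law of $S_n(x)$ under $\mu_N$ tends to $\nu$, and
\begin{equation}\label{stable}
\mu_N\{x:k\in S_{n+1}(x)\setminus S_n(x)\}\to0\quad\text{for every }k\in\Gamma .
\end{equation}
Since $\theta$ depends only on $K$ and $\ell$, alternative (a) of Proposition \ref{walk} eventually fails. So (b) provides $(\Gamma_n,\epsilon_n)$-joinings of $\mu_N$. Push them forward by $x\mapsto S_n(x)$ in each coordinate, and take a limit point. Its marginals are $\nu$. It is conjugation invariant by \eqref{approx} and \eqref{stable}. It gives the clopen event in \eqref{common} probability at most $1-1/(20\ell)$, a contradiction.
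\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
URP gives (1) by \cite[Theorem 9.2]{Me}. Dimension zero is equivalent to the small boundary property \cite[Theorem 5.1]{Me}, which gives (2). An orbit equivalence identifies the invariant measures and therefore preserves $\dim(X,\Gamma)$, which gives (3). Generic almost embedding holds whenever $\dim(X,\Gamma)<d/2$ \cite[Theorem 10.1]{Me}. Generic embedding holds for free systems with URP, comparison and mean dimension less than $d/2$, by the refinement in \cite{GuL} of \cite[Theorem A]{Na}. This gives (4).
\end{proof}

\end{document}
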